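# Entropy solutions of the relativistic and classical Euler equations without a power law at vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence, compactness and the Newtonian limit for bounded entropy solutions, with vacuum, of the one-dimensional barotropic Euler equations, for every light speed $c\in(0,\infty]$. Earlier results assume that the pressure is asymptotic to a power of the density at vacuum. We assume only bounds on the local adiabatic exponent. This exponent may oscillate without a limit, cross the value $3$ infinitely often, or tend to $1$. The main step is a new reduction of Young measures that uses no expansion of the entropy kernel.

## 1. Results

### The equations

Put $\varepsilon=c^{-2}\ge0$. A state consists of a density $\rho\ge0$ and a rapidity $v$. Write
$$\mathrm{ch}=\cosh(\sqrt\varepsilon v),\qquad \mathrm{sh}=\sinh(\sqrt\varepsilon v)/\sqrt\varepsilon,$$
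with $\mathrm{sh}=v$ if $\varepsilon=0$. The velocity is $u=\mathrm{sh}/\mathrm{ch}$. Given a pressure $p(\rho)$, set
$$\sigma=\sqrt{p'},\quad n=\rho\exp\Big(-\int_0^\rho\frac{\varepsilon p\,ds}{s(s+\varepsilon p)}\Big),\quad h=\frac{\rho+\varepsilon p}{n},\quad k=\int_0^\rho\frac{\sigma\,ds}{s+\varepsilon p}.$$
The Riemann invariants are $w=v+k$ and $z=v-k$. The (density, flux) pairs of baryon number, momentum and energy are
$$J_b=n(\mathrm{ch},\mathrm{sh}),\quad J_m=(nh\,\mathrm{sh}\,\mathrm{ch},\ nh\,\mathrm{sh}^2+p),\quad J_e=(nh\,\mathrm{ch}^2-\varepsilon p,\ nh\,\mathrm{sh}\,\mathrm{ch}).$$
We treat both systems considered by Chen and Schrecker [3]:
$$\text{(B)}\quad \operatorname{div}_{t,x}J_b=\operatorname{div}_{t,x}J_m=0,\qquad\qquad \text{(E)}\quad \operatorname{div}_{t,x}J_e=\operatorname{div}_{t,x}J_m=0 .$$
Either is written $U_t+\mathcal F(U)_x=0$. For $\varepsilon=0$ both are the classical Euler system.

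An *entropy solution* is a bounded weak solution satisfying $\eta_t+q_x\le0$, with the initial term included, for every smooth weak entropy pair $(\eta,q)$ with $\eta$ convex in $U$. These pairs are constructed in Lemma 4.

### Hypotheses and theorems

Fix $\bar\rho>0$, and let $\Gamma=1+\rho p''/p'$ be the local adiabatic exponent.

**(H1) Causality and genuine nonlinearity.** We have $p\in C^3(0,\bar\rho]$, $p(0+)=0$, and on $(0,\bar\rho]$
$$p'>0,\qquad \varepsilon p'<1,\qquad (\rho+\varepsilon p)p''+2p'(1-\varepsilon p')>0 .$$
For system (B) we also assume $(\rho+\varepsilon p)p''+2p'(1-\sqrt{\varepsilon p'})^2\ge0$. Both conditions on $p''$ hold if $p$ is convex.

**(H2) Bounds at vacuum.** The integral $\int_0^{\bar\rho}\sigma\,d\rho/\rho$ is finite. The function $\Gamma$ is bounded, and its variation on $[\rho/2,\rho]$ is bounded uniformly in $\rho\le\bar\rho$. At least one of the following holds:
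$$\text{(a)}\quad \liminf_{\rho\to0}\Gamma(\rho)>1,\qquad\qquad \text{(b)}\quad \liminf_{\rho\to0}p'(\rho)/\rho^2>0 .$$

Condition (b) holds whenever $\Gamma\le3$ near vacuum. In particular, one of (a), (b) holds whenever $\Gamma$ has a limit.

**Theorem 1.** Let $\varepsilon\ge0$ and assume (H1) and (H2). Let $\mathcal T=\{z_0\le z\le w\le w_0\}$, where $0<w_0-z_0\le 2k(\bar\rho)$.

1. For all measurable initial data with values in $\mathcal T$, there is a global entropy solution with values in $\mathcal T$. It satisfies the entropy inequality for every convex entropy pair that is continuous on $U(\mathcal T)$ and $C^1$ away from vacuum.
2. Let $\varepsilon_j\to\varepsilon$, and suppose the assumptions also hold for each $\varepsilon_j$. Every sequence $U^j$ of entropy solutions with parameters $\varepsilon_j$ and values in $\mathcal T$ has a subsequence converging a.e. and in $L^r_{\rm loc}$ for $r<\infty$. If the initial data converge a.e., the limit is an entropy solution with parameter $\varepsilon$ and the limiting data.

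Part 2 gives compactness of the solution operator when $\varepsilon_j=\varepsilon$, and the Newtonian limit when $\varepsilon=0$.

The condition on $\mathcal T$ says only that this invariant region lies in the density range where (H1) holds. If (H1) holds at all densities and $k(\infty)=\infty$, then all data with $\sup\rho_0<\infty$ and $\sup|u_0|<c$ are allowed.

Theorem 1 rests on the following result, in which $\wedge$ denotes the determinant on $\mathbb R^2$.

**Theorem 2.** Under the same assumptions, let $\nu$ be a probability measure on $\mathcal T$ such that
$$\int J_1\wedge J_2\,d\nu=\int J_1\,d\nu\wedge\int J_2\,d\nu \tag{1.1}$$
for all smooth weak entropy pairs $J_1,J_2$. Then $\nu$ is a Dirac mass or is concentrated on the vacuum line.

### Previous results and what is new

For the classical system with $p=\kappa\rho^\gamma$, existence is due to DiPerna [7], Ding–Chen–Luo and Chen [6], Lions–Perthame–Tadmor [13] and Lions–Perthame–Souganidis [12]. Chen–LeFloch [2] and Makino [14] treated perturbations of power laws with $\gamma<3$. A preprint of K. Chen [4] states a classical existence theorem for $C^2$ pressures such that $p/\rho^\gamma$ has positive limits at $0$ and $\infty$, with $\gamma>1$.

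For relativistic fluids, Smoller–Temple [17] and LeFloch–Yamazaki [11] treated the linear pressure law, and Hsu–Lin–Makino [8] treated special laws for large $c$. Chen–Schrecker [3] proved existence, compactness and the Newtonian limit for sufficiently large $c$, assuming
$$p=\kappa\rho^\gamma(1+P),\qquad 1<\gamma<3,\qquad |P^{(j)}|\le C\rho^{\gamma-1-j}\quad(0\le j\le4).$$

The most general relativistic theory I know is that of Le Floch and LeFloch. In [9] they construct entropy kernels for unrestricted velocities and every $\gamma>1$. Their vacuum assumption is
$$\frac{\rho^2p'}{(\rho+\varepsilon p)^2}=\kappa\rho^{\gamma-1}(1+r),\qquad r(0+)=0,\qquad \int_0\big(|r'|+\rho|r''|\big)\,d\rho<\infty. \tag{1.2}$$
In [10, Theorem 9.5] they state a finite-energy reduction theorem, again under asymptotic conditions at vacuum and at large density.

Theorem 1 removes the restrictions on $c$ and $\gamma$ in [3]. Its advance beyond all the work above is that **the pressure need not be asymptotic to a power law**. To my knowledge this is new even for the classical Euler equations.

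The vacuum hypothesis of [3] and condition (1.2) each force $\Gamma$ to have finite total variation near $0$ and a limit $\gamma>1$. They are therefore special cases of (H2)(a). The following laws satisfy (H1) and (H2) near vacuum, and none is asymptotic to a power law:

- $p'=\rho^{\gamma-1}|\log\rho|^s$, with $\gamma>1$ and $s\ne0$.
- $p'=\rho^3e^{2\sin\log\rho}$, for which $\Gamma$ oscillates between $2$ and $6$.
- $p'=|\log\rho|^{-4}$, for which $\Gamma\to1$.

We do not treat laws with $\int_0\sigma\,d\rho/\rho=\infty$, such as the linear law, or the finite-energy setting of [10].

**Method.** We first use high-frequency entropies to show that the distributions of $w$ and $z$ away from vacuum are singular measures. At points where these distributions have zero density, we then construct entropies whose singular part is invisible to $\nu$. Comparing them with exponential entropies reduces $\nu$ to a point.

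The use of exponential entropies at the edges of the support goes back to DiPerna [7], and that of one-sided entropies to Serre [16]. The high-frequency step is related to the cancellation of singularities in [2, 12]. The rest-frame entropy equations, the positivity of their kernel and the two conditions on $p''$ in (H1) appear in [9]. We derive what we need of them.

## 2. Weak entropies

From now on, primes denote $d/dk$ on functions of $k$, and $\bar k=k(\bar\rho)$. Put
$$\beta=\frac{1+\sigma'-\varepsilon\sigma^2}{2\sigma},\qquad Z=\frac{n\sigma}{h}.$$
Then
$$n'=n/\sigma,\qquad h'=\varepsilon\sigma h,\qquad \sigma'=\tfrac12(1+\varepsilon p/\rho)(\Gamma-1),\qquad Z'=2\beta Z.$$
Genuine nonlinearity says that $\beta>0$. Since $\Gamma$ is bounded, $\sigma$ varies by a bounded factor on each interval $[\rho/2,\rho]$. Hence $\sigma\lesssim k$, the integral defining $n$ converges, $n\approx\rho$, and $Z(0+)=0$.

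Extend $\beta$ to a nonnegative $C^1$ function on $(0,\infty)$ that vanishes for $k\ge K$, where $K>\bar k$. Extend $Z$ by $Z'=2\beta Z$. Set
$$\mathcal B(k)=\int_k^\infty(|\beta'|+\beta^2)\ \ge\ \beta(k).$$

**Lemma 3.** In case (a), $k\mathcal B\lesssim1$ on $(0,\infty)$ and $k\beta\gtrsim1$ on $(0,\bar k]$. In case (b), $\rho\mathcal B\lesssim1$ and $d\rho/dk\lesssim1$ on $(0,\bar k]$.

*Proof.* The function $2\sigma\beta$ is bounded and has uniformly bounded variation on the intervals $[\rho/2,\rho]$. Each such interval therefore contributes $O(1/\sigma)$ to $\mathcal B$, and
$$\mathcal B\lesssim1+\int_\rho^{\bar\rho}\frac{ds}{s\,\sigma(s)}.$$
In case (a), there is $\vartheta>0$ with $\sigma(s)\gtrsim(s/\rho)^\vartheta\sigma(\rho)$ for $s\ge\rho$. Thus $k\approx\sigma$ and $\mathcal B\lesssim1/\sigma$. Also $\liminf_{\rho\to0}2\sigma\beta>1$. In case (b), use $\sigma\gtrsim\rho$. ∎

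Let $\mathbf a=(\mathrm{ch},\mathrm{sh})$ and $\mathbf b=(\varepsilon\,\mathrm{sh},\mathrm{ch})$, so that $\mathbf a\wedge\mathbf b=1$. Suppose that
$$F_k=G_v,\qquad G_k+2\beta G=F_v. \tag{2.1}$$
Put $J=n(F\mathbf a+\sigma G\mathbf b)$, $X=F+\sigma G_v$ and $Y=F_v+\varepsilon\sigma G$. Differentiation gives
$$dJ=X\,(\mathbf a\,dn+n\mathbf b\,dv)+Y\,(\sigma^2\mathbf b\,dn+n\mathbf a\,dv). \tag{2.2}$$
The three physical currents have this form:

| Current | $(F,\sigma G)$ | $(X,Y)$ |
|---|---|---|
| $J_b$ | $(1,0)$ | $(1,0)$ |
| $J_m$ | $(\rho\,\mathrm{sh},\,p\,\mathrm{ch})/n$ | $h(\mathrm{sh},\mathrm{ch})$ |
| $J_e$ | $(\rho\,\mathrm{ch},\,\varepsilon p\,\mathrm{sh})/n$ | $h(\mathrm{ch},\varepsilon\,\mathrm{sh})$ |

For either system, the two vectors $(X,Y)$ form a basis. Hence $dJ$ is a linear combination of the differentials of the two conserved currents, which means that $J=(\eta,q)$ is an entropy pair.

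**Lemma 4.** For each *profile* $\psi\in C^\infty(\mathbb R)$, system (2.1) has a unique $C^1$ solution on $k>0$ that extends continuously to $k=0$ with value $(\psi,0)$. There are probability measures $P_k^\pm$ on $[-k,k]$ such that
$$(F\pm G)(k,v)=\int\psi(v+s)\,P_k^\pm(ds),\qquad G=\frac1Z\int_0^kZF_v . \tag{2.3}$$
The solution and its $v$-derivatives depend continuously on $\varepsilon$, uniformly on $\mathcal T$.

*Proof.* The functions $F_\pm=F\pm G$ satisfy $(\partial_k\mp\partial_v)F_\pm=\beta(F_\mp-F_\pm)$. This evolution in $k$ has unit propagation speed, commutes with translations in $v$, and preserves constants and positivity.

Start it at $k_0>0$ with $(F,G)=(\psi,0)$. All $v$-derivatives are locally bounded, uniformly in $k_0$. Since $(ZG)_k=ZF_v$ and $Z$ is nondecreasing, $G$ and its $v$-derivatives are $O(k)$. Hence $F-\psi=O(k^2)$. Arzelà–Ascoli gives a solution as $k_0\to0$.

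Uniqueness follows from the maximum principle started at $k_0\to0$, and (2.3) follows from positivity. The same compactness, together with uniqueness, gives continuity in $\varepsilon$. ∎

The resulting pairs $J^\psi$ are the *smooth weak entropy pairs*. We encode each by
$$\Psi=(f,g)=\sqrt Z\,(F+G,\ F-G),$$
which we call the *wave* with profile $\psi$. It solves
$$(\partial_k-\partial_v)f=\beta g,\qquad(\partial_k+\partial_v)g=\beta f, \tag{2.4}$$
or equivalently $f_z=-\beta g/2$ and $g_w=\beta f/2$. Moreover,
$$J_1\wedge J_2=\tfrac12nh\,[\Psi_1,\Psi_2],\qquad[\Psi_1,\Psi_2]:=g_1f_2-f_1g_2 .$$
The reflection $v\mapsto-v$, $f\leftrightarrow g$ preserves (2.4) and (1.1).

## 3. Exponential waves

For $a\in\mathbb C$, the wave with profile $e^{av}$ is $e^{av}(f_a(k),g_a(k))$. It is entire in $a$, and
$$f_a'=af_a+\beta g_a,\qquad g_a'=-ag_a+\beta f_a,\qquad g_a=f_{-a}. \tag{3.1}$$
For $\operatorname{Re}a\ge0$ we have $(|f_a|^2-|g_a|^2)'\ge0$. Hence $f_a\ne0$, and $r_a=g_a/f_a$ satisfies
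$$|r_a|\le1,\qquad r_a'=-2ar_a+\beta(1-r_a^2),\qquad r_a(0+)=1. \tag{3.2}$$
Put $A(a)=e^{-aK}f_a(K)$.

**Real exponents.** Here $f_a,g_a>0$. The identity $(g_af_b-f_ag_b)'=(b-a)(g_af_b+f_ag_b)$ gives
$$g_af_b-f_ag_b>0\qquad(a<b). \tag{3.3}$$
In particular, $r_a$ decreases in $a$. Duhamel's formula for (3.2) on $[k/2,k]$ gives, for $a>0$,
$$r_a(k)\le e^{-ak}+\frac{\mathcal B(k/2)}{2a},\qquad 2ar_a\to\beta\ \text{ locally uniformly as }a\to\infty. \tag{3.4}$$
Since $e^{-ak}f_a(k)$ is nondecreasing, (2.3) gives $A(a)\ge e^{-2ak}\sqrt{Z(k)}$ for every $k\in(0,K]$. Thus
$$A(a)\ge e^{-o(a)}\qquad(a\to+\infty). \tag{3.5}$$

**Imaginary exponents.** For $\xi>0$ we have $g_{i\xi}=\overline{f_{i\xi}}$. The function $\mathsf f(k)=e^{-i\xi k}f_{i\xi}(k)$ therefore solves $\mathsf f'=\beta e^{-2i\xi k}\bar{\mathsf f}$. Integration by parts gives
$$\mathsf f(k_2)-\mathsf f(k_1)=\frac1{2i\xi}\Big\{-\big[\beta e^{-2i\xi k}\bar{\mathsf f}\,\big]_{k_1}^{k_2}+\int_{k_1}^{k_2}\big(\beta'e^{-2i\xi k}\bar{\mathsf f}+\beta^2\mathsf f\big)\,dk\Big\}. \tag{3.6}$$
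Taking $k_2=K$, we obtain
$$\Big|\frac{\mathsf f(k)}{A(i\xi)}-1\Big|\le\frac{2\mathcal B(k)}{\xi}\qquad\text{if }\xi\ge2\mathcal B(k). \tag{3.7}$$

The next lemma controls the states near vacuum, where (3.7) does not apply. Define
$$Q(k,\xi)=\frac{\operatorname{Im}\big(f_{i\xi}(k)^2\big)}{|A(i\xi)|^2},\qquad m(\xi)=\int_1^\infty\frac{\xi\,db}{(b^2+\xi^2)^2},\qquad\Lambda(t)=\min(t,1/t).$$
Note that $m(\xi)\approx\min(\xi,\xi^{-2})$ and $|\xi^jm^{(j)}|\lesssim_j m$.

**Lemma 5.** For $0<k\le\bar k$ and $a>0$,
$$\frac1\pi\int_{\mathbb R}\frac{a}{a^2+\xi^2}\,\frac{|f_{i\xi}(k)|^2}{|A(i\xi)|^2}\,d\xi\le1. \tag{3.8}$$
In case (a), uniformly in $0<k\le\bar k$ and $\tau>0$,
$$\int_0^\infty m(\tau\xi)\,Q(k,\xi)\,d\xi\gtrsim\tau^{-1}\Lambda(k/\tau). \tag{3.9}$$

*Proof.* We use a Weyl-function argument. For $\operatorname{Re}a\ge0$, let $(\tilde f,\tilde g)$ solve the differential equations (3.1) with value $(0,1)$ at $K$. Then $|\tilde g|^2-|\tilde f|^2\ge1$ on $(0,K]$. The ratio $\tilde r=-\tilde f/\tilde g$ solves
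$$-\tilde r'=-2a\tilde r+\beta(1-\tilde r^2),\qquad\tilde r(K)=0.$$
Hence $-|\tilde r|'\le\beta(1-|\tilde r|^2)$, so $|\tilde r(k)|\le\tanh\int_k^K\beta<1$.

The Wronskian $f_a\tilde g-g_a\tilde f$ equals $f_a(K)$. For fixed $k$, the functions
$$R(a)=\frac{r_a+\tilde r}{1+r_a\tilde r}=\frac{g_a\tilde g-f_a\tilde f}{f_a(K)},\qquad S(a)=\frac{1-r_a\tilde r}{1+r_a\tilde r}=\frac{f_a\tilde g+g_a\tilde f}{f_a(K)}$$
are bounded and analytic on $\operatorname{Re}a\ge0$, and real for real $a$. For $a=i\xi$,
$$(f_a,g_a)=f_a(K)\,(\bar{\tilde g},\bar{\tilde f})+\overline{f_a(K)}\,(\tilde f,\tilde g).$$
Substitution gives $\operatorname{Re}S(i\xi)=|f_{i\xi}|^2/|A|^2$ and $\operatorname{Im}R(i\xi)=-Q$.

For $a>0$, comparison shows that $\tilde r$ is nonincreasing in $a$ and that $0\le\tilde r\le\mathcal B(k)/2a$. Thus $S(a)\le1$, and Poisson's formula gives (3.8).

Cauchy's formula with the kernel $(\zeta-a)^{-2}-(\zeta+a)^{-2}$ gives
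$$-\frac{dR}{da}=\frac4\pi\int_0^\infty\frac{a\xi}{(a^2+\xi^2)^2}\,Q\,d\xi .$$
The left side of (3.9) therefore equals
$$\frac\pi{4\tau^2}\int_{1/\tau}^\infty\Big(-\frac{dR}{da}\Big)\frac{da}a.$$
The function $R$ is nonincreasing on $(0,\infty)$, and $r_a\le R\le r_a+\tilde r$. In case (a) this yields $R\approx1/(ak)$ for $ak\ge1$. The upper bound follows from (3.4). For the lower bound, choose $c_0\le1$ with $\beta\ge c_0/k$ on $(0,k]$. The constant $c_0/(4ak)$ is then a subsolution of (3.2) on that interval.

Let $a_0=\max(1/\tau,1/k)$, and restrict the integral to $[a_0,Ca_0]$ with $C$ a large constant. It is bounded below by a multiple of $\tau^{-2}a_0^{-2}k^{-1}=\tau^{-1}\Lambda(k/\tau)$. ∎

## 4. First consequences of the commutation relation

In Sections 4–6, $\nu$ satisfies (1.1) and is not concentrated on vacuum. Define a finite measure on $\{k>0\}$ by $d\mu=\frac12nh\,d\nu$. Then
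$$\int\rho^{-1}d\mu\le1. \tag{4.1}$$
Write $\mathbf j(\Psi)=\int J\,d\nu$ for the *mean* of a wave. Relation (1.1) becomes
$$\int[\Psi_1,\Psi_2]\,d\mu=\mathbf j(\Psi_1)\wedge\mathbf j(\Psi_2). \tag{4.2}$$

Let $w_+$ be the $\mu$-essential supremum of $w$ and $z_-$ the $\mu$-essential infimum of $z$. Let $V=(w_+,z_-)$. We say that a wave is *left of $x$* if its profile vanishes on $[x,\infty)$. Such a wave vanishes where $z\ge x$. Likewise, a wave is *right of $y$* if its profile vanishes on $(-\infty,y]$, and it then vanishes where $w\le y$.

For $a>0$, put $\alpha_a(k)=\exp(-\int_k^\infty\beta r_a)$, which increases to $1$ as $a\to\infty$. The waves with profiles $e^{a(v-w_+)}/A(a)$ and $e^{-a(v-z_-)}/A(a)$ are
$$\Psi_a^+=e^{-a(w_+-w)}\alpha_a\,(1,r_a),\qquad\Psi_a^-=e^{-a(z-z_-)}\alpha_a\,(r_a,1). \tag{4.3}$$

**Lemma 6.** Let $x>z_-$ and $y<w_+$.

1. For some $c_0>0$, $\Psi_a^+$ differs from a wave right of $y$ by $O(e^{-c_0a})$, both uniformly on $\operatorname{supp}\mu$ and in its mean. The same holds for $\Psi^-_a$ and waves left of $x$.
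2. The means of waves right of $y$ span $\mathbb R^2$. So do the means of waves left of $x$.
3. For $a\ge1$, $\ \mathbf j(\Psi_a^-)\wedge\mathbf j(\Psi_a^+)\gtrsim|\mathbf j(\Psi_a^-)|\,|\mathbf j(\Psi_a^+)|$. Moreover, $V\in\operatorname{supp}\mu$.

*Proof.* For part 1, cut off the profile and use (2.3) and (3.5). These also give $|\mathbf j(\Psi_a^\pm)|\le e^{o(a)}$. By (3.3) and (3.4),
$$\mathbf j(\Psi^+_a)\wedge\mathbf j(\Psi^+_{2a})=\int e^{-3a(w_+-w)}\alpha_a\alpha_{2a}(r_a-r_{2a})\,d\mu\ge e^{-o(a)}. \tag{4.4}$$
Together with part 1 and reflection, this proves part 2 and shows that $|\mathbf j(\Psi_a^\pm)|\ge e^{-o(a)}$.

For a positive profile, $J$ is a nonnegative combination of $\mathbf a\pm\sigma\mathbf b$. Its mean therefore lies in a fixed cone $\{|q|\le C\eta\}$. By (3.3) and (4.2), the slope of the mean for the profile $e^{av}$ is strictly increasing in $a\in\mathbb R$. So for $a\ge1$ the angle between $\mathbf j(\Psi_a^-)$ and $\mathbf j(\Psi_a^+)$ stays away from $0$ and $\pi$. This is the inequality in part 3.

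By part 1, some wave left of $x$ and some wave right of $y$ now have independent means. Then (4.2) gives $\mu\{z<x,\ w>y\}>0$. Since $x$ and $y$ were arbitrary, $V\in\operatorname{supp}\mu$. ∎

## 5. The marginals are singular

**Proposition 7.** The $w$-marginal and the $z$-marginal of $\mu$ are singular with respect to Lebesgue measure.

Let $\mu_0$ be the sum of the two marginals. Up to a Lebesgue null set, $(z_-,w_+)$ is a countable union of compact sets $E$ satisfying
$$\mu_0([y-r,y+r])\le C_E\,r\qquad(y\in E,\ r>0). \tag{5.1}$$
On such a set, $\mu_0$ has bounded density. By reflection, it suffices to prove $\mu\{w\in E\}=0$. Constants below may depend on $E$ and $\nu$.

Fix $x\in(z_-,\min E)$ and put $3s_0=\min E-x$. Choose real waves $(f^i,g^i)$, $i=1,2$, left of $x$ and with independent means. Let $\mu_i$ be the $w$-marginal of $g^i\mu$, so that $|\mu_i|\lesssim\mu_0$.

For a complex wave $\Psi=(f,g)$, put
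$$W=\operatorname{Im}(\bar gf)=[\operatorname{Re}\Psi,\operatorname{Im}\Psi].$$
A superscript $(y)$ will denote the substitution $v\mapsto v-y$. Applying (4.2) twice gives
$$\int W^{(y)}d\mu\le|\mathbf j(\Psi^{(y)})|^2\lesssim\sum_{i=1}^2|I_i(y)|^2,\qquad I_i(y)=\int_{z<x}\big(g^if^{(y)}-f^ig^{(y)}\big)\,d\mu. \tag{5.2}$$
We shall choose high-frequency waves for which the left side detects $\mu\{w\in E\}$ while the right side is small. Let $T$ be the Fourier multiplier $1/(i\xi)$ in $v$.

### 5.1. Case (b)

Fix $0<b<1$. Choose $\varphi\in C_c^\infty(1,1+b)$ such that $\phi(s)=\int\varphi(\xi)e^{i\xi s}d\xi$ has $L^2$ norm $1$. Put $\phi_\delta=\delta^{-1/2}\phi(\cdot/\delta)$ and
$$(f,g)=\delta^{1/2}\int\varphi(\delta\xi)\,e^{i\xi v}(f_{i\xi},g_{i\xi})\,\frac{d\xi}{A(i\xi)} .$$
Norms in this subsection are taken in $L^2(dv)$ at fixed $k$. Implicit constants may depend on $b$.

**Uniform bounds.** By (3.8) with $a=1/\delta$, we have $\|f\|=\|g\|\lesssim1$. With (3.7) and Lemma 3, this gives
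$$\|f-\phi_\delta(w)\|\lesssim\delta/\rho\qquad(0<k\le\bar k). \tag{5.3}$$
Integrating $\partial_k(|f|^2-|g|^2)=\partial_v(|f|^2+|g|^2)$ from vacuum gives, for every $s$,
$$\|g\|_{L^2(w<s)}\le\|f\|_{L^2(w<s)} . \tag{5.4}$$

Let $0<k_1\le k$ and $s>0$. By Plancherel and (5.3), the values of $g$ at levels $k$ and $k_1$, viewed as functions of $z$, differ by $O(\delta/\rho(k_1))$. Applying (5.3) and (5.4) at level $k_1$, we obtain
$$\|g\|_{L^2(z<-2k_1-s)}\lesssim\delta/\rho(k_1)+\delta/s . \tag{5.5}$$
Take $k_1=k-s$, with $s$ a small fixed multiple of $\rho(k)$. Lemma 3 gives $\rho(k_1)\ge\rho(k)/2$, so $\|g\|_{L^2(w<s)}\lesssim\delta/\rho$. Also $\|\phi_\delta\|_{L^2(w>s)}\lesssim\delta/\rho$. Together with (5.3), these yield
$$\delta^{-1}\int|W|\,dv\lesssim1/\rho . \tag{5.6}$$

**Asymptotics at fixed $k$.** By (3.6), (3.7) and the Riemann–Lebesgue lemma,
$$f=\phi_\delta(w)-\tfrac12\beta\,Tg-\tfrac12\Big(\int_k^\infty\beta^2\Big)T\phi_\delta(w)+o(\delta)\quad\text{in }L^2. \tag{5.7}$$
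Now put $s=\sqrt\delta$. Along lines $w=\text{const}$ we have $\partial_kf=\beta g$, and $f=\phi_\delta(w)$ at level $K$. So (5.4) and Gronwall's inequality show that $f$ and $g$ are $O(\delta^N)$ in $L^2(w<-s)$ for every $N$, locally uniformly in $k>0$.

Integrate $\partial_kg=\beta f$ along $z=\text{const}$ from level $k-s$. Using (5.3) and one integration by parts, we find that in $L^2(w<s)$
$$g=\int_{k-s}^k\beta(r)\,\phi_\delta(z+2r)\,dr+o(\delta)=\tfrac12\beta(k)\,T\phi_\delta(w)+o(\delta).$$
On $w>s$, both $\phi_\delta$ and $T\phi_\delta$ have norm $O(\delta^N)$. Hence (5.7) gives
$$\bar gf=\tfrac12\beta\big(\phi_\delta\,\overline{T\phi_\delta}-\bar g\,Tg\big)+o(\delta)\quad\text{in }L^1 .$$
On the frequencies present, $T+i\delta$ has norm at most $b\delta$. Also $\|g\|\to1$. Thus $\delta^{-1}W$ differs from $\frac12\beta(|\phi_\delta(w)|^2+|g|^2)$ by at most $b\beta+o(1)$ in $L^1$. Writing $E^*$ for the set of density points of $E$, we obtain
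$$\liminf_{\delta\to0}\ \delta^{-1}\int_EW^{(y)}dy\ge\tfrac12\beta\,1_{E^*}(w)-b\beta . \tag{5.8}$$

**Conclusion.** Use (5.3), and (5.5) with $k_1=\min(k,s_0)$ and $s=s_0$. By Minkowski's inequality and (4.1),
$$I_i(y)=\int\phi_\delta(w-y)\,\mu_i(dw)+O(\delta)\quad\text{in }L^2(E).$$
The function $\phi$ is Schwartz and has mean zero. So $\delta^{-1/2}$ times this integral tends to zero for a.e. $y$, and by (5.1) it is bounded on $E$. Hence $\delta^{-1}\int_E|I_i|^2\to0$.

Integrate (5.2) over $E$. By (5.6) and (4.1), Fatou's lemma applies, and (5.8) gives
$$\int\beta\,1_{E^*}(w)\,d\mu\le2b\int\beta\,d\mu .$$
The last integral is finite by Lemma 3 and (4.1). Let $b\to0$. Since $\mu_0(E\setminus E^*)=0$, we conclude that $\mu\{w\in E\}=0$.

### 5.2. Case (a)

Now $\int\beta\,d\mu$ is not known to be finite. We use the positivity (3.9) in place of domination, and we must localize it near $E$. Define
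$$\|\phi\|_{\mathcal X}=\sup_{R\ge0}\,(1+R)\int_{|s|\ge R}|\phi|\,ds .$$
We use three elementary facts about this norm.

- It is bounded under convolution, and $\|\phi^{*j}\|_{\mathcal X}\le j^2\|\phi\|_{\mathcal X}\|\phi\|_1^{j-1}$. Indeed, $|s_1+\dots+s_j|\ge R$ forces some $|s_i|\ge R/j$.
- We have $\int(1+|s|)^{1/2}|\phi|\lesssim\|\phi\|_{\mathcal X}$.
- If $\phi$ has spectrum in $[\frac14,4]$, then $\phi=\phi*\varsigma$ for a fixed Schwartz function $\varsigma$. Hence $|\phi(s)|\lesssim\|\phi\|_{\mathcal X}/(1+|s|)$. On such functions, $T$ is also convolution with a fixed Schwartz function.

**Lemma 8.** Let $\varphi$ range over a $C^\infty$-bounded family of real functions supported in $[1,2]$. For $\delta>0$, put
$$(f,g)=\int\varphi(\delta\xi)\,e^{i\xi v}(f_{i\xi},g_{i\xi})\,\frac{d\xi}{|A(i\xi)|}.$$
Then $f=\delta^{-1}\Phi_k(w/\delta)$ and $g=\delta^{-1}\overline{\Phi_k(-z/\delta)}$, where $\|\Phi_k\|_{\mathcal X}\lesssim1$. The function $W$ is even in $v$, and
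$$\int_0^\infty|W(k,v)|\,\big(\delta+|v-k|\big)\,dv\lesssim\Lambda(k/\delta). \tag{5.9}$$
All bounds are uniform in $k$, $\delta$ and $\varphi$.

*Proof.* We have $g(k,v)=\overline{f(k,-v)}$, so $W$ is even. The bound $k\mathcal B\lesssim1$ is invariant under $\beta\mapsto\delta\beta(\delta\,\cdot)$, and multiplying $Z$ by a constant does not change $(f,g)$. We may therefore take $\delta=1$ and $Z(k_0)=1$, where $k_0$ is a large constant.

Fix a real $\varphi_0\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,3]$, and put
$$\Phi^0_k(s)=\int\varphi_0(\xi)\,e^{-i\xi k}f_{i\xi}(k)\,e^{i\xi s}d\xi .$$
By (2.3), $\|\Phi_k^0\|_{\mathcal X}\le C(k_0)$ for $k\le k_0$.

For $k>k_0$, formula (3.6) expresses $\Phi^0_k-\Phi^0_{k_0}$ as an integral over $r\in[k_0,k]$ of $T\Phi^0_r$ and $T\overline{\Phi^0_r(2r-\cdot)}$. The integrating measures have variation $O(1/\max(R,k_0))$ on $[R,\infty)$.

Let $M_1=\sup_k\|\Phi_k^0\|_1$ and $M=\sup_k\|\Phi_k^0\|_{\mathcal X}$. These are finite because $\beta$ vanishes for large $k$. To estimate the tail $|s|\ge R$, split the $r$-integral at $R/4$. This gives
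$$M_1\le C(k_0)+CM_1/k_0,\qquad M\le C(k_0)+CM_1+CM/k_0 .$$
Fixing $k_0$ large, we obtain $M\lesssim1$.

Next, $|A(i\xi)|\gtrsim1$ on $[\frac12,3]$. Indeed, (2.3) gives $|\mathsf f(1/3)|\ge\sqrt{Z(1/3)}\cos1$. We also have $|(\log|\mathsf f|)'|\le\beta$, and $|\mathsf f(k_0)|\le2|A|$ by (3.7).

We now follow the usual proof of the Wiener–Lévy lemma. The function $D=|\varphi_0A|^2$ is the Fourier transform of a function bounded in $\mathcal X$. Let $\xi_0\in[1,2]$, and multiply $D/D(\xi_0)-1$ by a smooth cutoff of width $b$ around $\xi_0$. By the moment bound above, the product is the transform of a function with $L^1$ norm $O(b^{1/2})$ and $\mathcal X$ norm $O_b(1)$. For small fixed $b$, the binomial series for $D^{-1/2}$ near $\xi_0$ therefore converges in $\mathcal X$.

A partition of unity shows that $\varphi/|A|$ is the transform of some $\Phi^*$ bounded in $\mathcal X$. Hence $\Phi_k=\Phi^**\Phi_k^0$ is bounded in $\mathcal X$.

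If $v\ge0$, then $w\ge k$. So the integral in (5.9) is at most
$$\sup_v\,(1+|z|)|g|\cdot\int_{w\ge k}|f|\lesssim1/k .$$
For $k\le1$, use instead $W=\operatorname{Im}\big(\bar g(f-g)\big)$ and $\|f-g\|_1\lesssim k$. The last bound follows from the second formula in (2.3), applied to the wave defining $\Phi_k^0$, followed by convolution with $\Phi^*$. ∎

**A localized positive bracket.** Fix a real $\chi\in C_c^\infty(1,2)$ with $\int\chi(t)^2dt/t=1$. For $t,\tau>0$, apply Lemma 8 with
$$\delta=t\tau,\qquad\varphi(\xi)=\chi(\xi)\sqrt{m(\xi/t)/m(1/t)} .$$
Denote the resulting quantities by $W_t$ and $I_{i,t}$. By Plancherel and (3.9),
$$\int_0^\infty m(1/t)\int W_t\,dv\,\frac{dt}t=2\pi\int_0^\infty m(\tau\xi)\,Q\,d\xi\gtrsim\tau^{-1}\Lambda(k/\tau). \tag{5.10}$$

Let $d(y)=\operatorname{dist}(y,E)$, $0<\kappa<s_0$, $L>1$ and $\ell=L\tau$. Put
$$\theta_0=(1+d/\ell)^{-1},\qquad\theta=(\theta_0-\ell/\kappa)_+,\qquad\Theta=\theta(w)+\theta(z).$$
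The weight $\theta$ is supported in $\{d\le\kappa\}$ and tends to $1_E$ as $\tau\to0$. It satisfies
$$|\theta(y+s)-\theta(y)|\le\big(\theta(y)/\ell+1/\kappa\big)|s| .$$
By evenness of $W_t$ and (5.9),
$$\begin{aligned}\int\theta(y)W_t^{(y)}dy&=\int_0^\infty\big(\theta(v+s)+\theta(v-s)\big)W_t(k,s)\,ds\\&=\frac\Theta2\int W_t\,dv+O\Big(\Big(\frac\Theta\ell+\frac1\kappa\Big)\Lambda\Big(\frac k{t\tau}\Big)\Big).\end{aligned}$$

Integrate this against $m(1/t)\,dt/t$ over $(0,L)$. We have $m(1/t)\approx\min(t^2,1/t)$ and $\Lambda(k/t\tau)\le\max(t,1/t)\Lambda(k/\tau)$. The errors therefore total
$$O\Big((1+\log L)\Big(\frac{\Theta}{L\tau}+\frac1\kappa\Big)\Lambda(k/\tau)\Big).$$
The omitted range $t>L$ contributes $O(\Lambda(k/\tau)/L\tau)$ to (5.10). Fix $L$ large, independently of $\tau$ and $\kappa$. Then, for some $c_1>0$,
$$\int_0^Lm(1/t)\int\theta(y)\,W_t^{(y)}dy\,\frac{dt}t\ \ge\ \Big(\frac{c_1\Theta}{\tau}-\frac C\kappa\Big)\Lambda(k/\tau).$$
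As $\tau\to0$, we have $\int\Lambda(k/\tau)\,d\mu\to0$ and $\tau^{-1}\Lambda(k/\tau)\to1/k$. Fatou's lemma and (5.2) give
$$\int\frac{1_E(w)}k\,d\mu\lesssim\liminf_{\tau\to0}\sum_i\int_0^Lm(1/t)\int\theta\,|I_{i,t}|^2dy\,\frac{dt}t . \tag{5.11}$$

**The right side is small.** Put $\phi_\delta=\delta^{-1}\Phi_K(\cdot/\delta)$. The $L^1$ and pointwise tail bounds show that $\delta^{-1}\Phi_k(\cdot/\delta)$ has $L^2$ norm $O(\sqrt\delta/s)$ outside $[-s,s]$.

If $z<x$ and $y\in\operatorname{supp}\theta$, then $y-z\ge2s_0$. So $g^{(y)}=O(\sqrt\delta)$ in $L^2(\operatorname{supp}\theta)$. The same bound holds for $f^{(y)}-\phi_\delta(w-y)$: use the tail bound if $k\le s_0/2$, and (3.7) otherwise. Therefore
$$I_{i,t}(y)=\int\phi_\delta(w-y)\,\mu_i(dw)+O(\sqrt\delta)\quad\text{in }L^2(\operatorname{supp}\theta).$$
Split $\mu_i$ into three parts, in the manner of Calderón and Zygmund.

- The part on $E$ has an $L^2$ density. The transform of $\phi_\delta$ is bounded and supported in $|\xi|\ge1/\delta$. So this contribution is bounded in $L^2$ and tends to zero.
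- The part on $\{d\ge2\kappa\}$ contributes $O(\sqrt\delta/\kappa)$, by the tail bound.
- Let $\mu'$ be the part on $\{0<d<2\kappa\}$, and put $N(y)=\int\delta^{-1}\varsigma((w-y)/\delta)\,\mu'(dw)$. By (5.1), $|N|\lesssim1+d/\delta\le L/(t\theta_0)$. Since $\|N\|_1\lesssim\|\mu'\|$, we get $\int\theta_0|N|^2\lesssim\|\mu'\|/t$. The contribution of $\mu'$ is $N*\phi_\delta(-\,\cdot)$. It obeys the same bound by Minkowski's inequality, because $\theta_0(y+s)\le(1+|s|/\delta)\theta_0(y)$ and $\int(1+|s|)^{1/2}|\Phi_K|\lesssim1$.

Thus $\int\theta|I_{i,t}|^2\le C_\kappa/t$ for small $\tau$, and
$$\limsup_{\tau\to0}\int\theta\,|I_{i,t}|^2\lesssim t^{-1}\mu_0\{0<d<2\kappa\}$$
with a constant independent of $\kappa$. Since $\int_0^Lm(1/t)\,t^{-2}dt<\infty$, the right side of (5.11) is $O(\mu_0\{0<d<2\kappa\})$. This tends to zero with $\kappa$. Hence $\mu\{w\in E\}=0$, and Proposition 7 is proved. ∎

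## 6. Proof of Theorem 2

By Proposition 7, $\mu_0$ has derivative zero at almost every point. Choose two such points with $z_-<x<y<w_+$. Let
$$\mathcal R=\{y\le w\le w_+,\ z_-\le z\le x\}.$$
This rectangle avoids vacuum, and $\mu(\mathcal R)>0$ by Lemma 6. In this section we regard $\beta$ as a function of $(w,z)$.

**Step 1. Two special solutions.** On the strip $\{w\ge y,\ z_-\le z\le x\}$, a continuous solution of (2.4) vanishing on $z=x$ satisfies
$$f=\frac12\int_z^x\beta g\,dz',\qquad g=\zeta(z)-\frac12\int_w^\infty\beta f\,dw',$$
where $\zeta$ is the value of $g$ at level $K$. This is a Volterra system in $z$. Its solution depends continuously on $\zeta$ in the uniform norm.

For a wave left of $x$, (2.3) gives $\zeta(z)=\int\psi(z+s)P(ds)$. Here $P$ is a positive measure on $[0,2K]$ with Laplace transform $A(a)$. By (3.5), $\min\operatorname{supp}P=0$.

Titchmarsh's theorem [18] states that $\min\operatorname{supp}$ is additive under convolution of nonzero compactly supported measures. A measure on $[z_-,x)$ that annihilates all these $\zeta$ has a convolution with $P$ vanishing on $(-\infty,x)$, so it is zero. By Hahn–Banach, every continuous solution on the strip that vanishes on $z=x$ is a uniform limit of waves left of $x$.

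Apply this to the solutions with $f=0$ on $z=x$ and $g=\zeta_j(z)$ on $w=w_+$, where $\zeta_j$ is continuous and
$$0\le\zeta_j\lesssim j,\qquad\operatorname{supp}\zeta_j\subset(x-1/j,x),\qquad\int\zeta_j=2/\beta(w_+,x).$$
For $z<x$, the pairs $(f,g-\zeta_j)$ converge boundedly to the solution $S^x=(f^x,g^x)$ of
$$f^x=\frac{\beta(w,x)}{\beta(w_+,x)}+\frac12\int_z^x\beta g^x\,dz',\qquad g^x=-\frac12\int_w^{w_+}\beta f^x\,dw' .$$
By the choice of $x$, we have $\int\zeta_j\,d\mu\to0$ and $\mu\{z=x\}=0$. So $S^x$ is a limit in $L^1(\mathcal R,\mu)$ of waves left of $x$. By (4.2) and Lemma 6(2), their means converge to a vector $\mathbf s_x$, and
$$\mathbf s_x\wedge\mathbf j(\Psi)=\int_{\mathcal R}[S^x,\Psi]\,d\mu\qquad\text{for every }\Psi\text{ right of }y.$$
Write $d=w_+-w$. Then $|g^x|\lesssim d$, and $f^x=1$ where $d=0$. Lemma 6(1) gives
$$\mathbf s_x\wedge\mathbf j(\Psi_a^+)=\int_{\mathcal R}e^{-ad}\alpha_a\,(g^x-r_af^x)\,d\mu+O(e^{-c_0a}). \tag{6.1}$$

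The reflected construction gives $S^y$ and $\mathbf s_y$ from waves right of $y$. As $\mathcal R$ shrinks to $V$, we have $S^x\to(1,0)$ and $S^y\to(0,1)$ uniformly on $\mathcal R$. Therefore
$$\mathbf s_x\wedge\mathbf s_y=\int_{\mathcal R}[S^x,S^y]\,d\mu=-(1+o(1))\,\mu(\mathcal R). \tag{6.2}$$
In particular, $\mathbf s_x\ne0$ when $\mathcal R$ is small.

**Step 2. The vertex is an atom.** Fix a small $\mathcal R$ and put
$$\mathcal L(a)=\frac1{\mu(\mathcal R)}\int_{\mathcal R}e^{-ad}d\mu,\qquad\Xi(a)=1-\log\mathcal L(a).$$
The function $\Xi\ge1$ is concave and nondecreasing. Since $V\in\operatorname{supp}\mu$, we have $\Xi(a)=o(a)$. Exponentially small errors are thus negligible compared with $\mathcal L(a)/a$.

Pairing $\Psi_a^+$ with two waves left of $x$ whose means are independent gives $|\mathbf j(\Psi_a^+)|\lesssim\mathcal L(a)$. By (6.1) and (3.4), splitting the integral at $ad=\Xi(a)$,
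$$|\mathbf s_x\wedge\mathbf j(\Psi_a^+)|\lesssim\frac1a\int_{\mathcal R}(1+ad)e^{-ad}d\mu\lesssim\frac{\Xi(a)\mathcal L(a)}a .$$
Since $\mathbf s_x\neq0$, these two bounds and the identity in (4.4) give, for large $a$,
$$\frac{\mathcal L(3a)}a\lesssim\mathbf j(\Psi_a^+)\wedge\mathbf j(\Psi_{2a}^+)\lesssim\frac{\Xi(2a)\,\mathcal L(a)\,\mathcal L(2a)}a .$$
Concavity gives $\Xi(2a)\le2\Xi(a)$ and $2\Xi(2a)\ge\Xi(a)+\Xi(3a)$. Taking logarithms, we obtain
$$\Xi(3a)\ge3\Xi(a)-2\log(C\,\Xi(a)).$$

Suppose $\Xi$ is unbounded. For large $a_0$, the numbers $\Xi_j=\Xi(3^ja_0)$ then satisfy $\Xi_{j+1}\ge3\Xi_j(1-\Xi_j^{-1/2})\ge2\Xi_j$. It follows that $\Xi_j\gtrsim3^j$, contradicting $\Xi(a)=o(a)$. So $\Xi$ is bounded, and $\mu\{w=w_+\}>0$. By reflection, $\mu\{z=z_-\}>0$.

By (4.2), (4.3) and dominated convergence, the limits $\mathbf e_\pm=\lim_{a\to\infty}\mathbf j(\Psi_a^\pm)$ exist. Every wave $\Psi=(f,g)$ satisfies
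$$\mathbf j(\Psi)\wedge\mathbf e_+=\int_{w=w_+}g\,d\mu,\qquad\mathbf e_-\wedge\mathbf j(\Psi)=\int_{z=z_-}f\,d\mu. \tag{6.3}$$
Taking $\psi=1$ shows that $\mathbf e_\pm\ne0$. Lemma 6(3) now gives
$$m_0:=\mu\{V\}=\mathbf e_-\wedge\mathbf e_+>0.$$

**Step 3. The edges carry no other mass.** By (6.1), (3.4) and dominated convergence,
$$-2a\,\mathbf s_x\wedge\mathbf j(\Psi_a^+)\longrightarrow\int_{\mathcal R\cap\{w=w_+\}}\beta\,d\mu>0 .$$
Hence $\mathbf s_x\wedge\mathbf e_+=0$, so $\mathbf s_x=t_+\mathbf e_+$ for some $t_+$. By (6.3), the left side equals $t_+\int_{w=w_+}2ar_a\alpha_a\,d\mu$. Thus $t_+>0$, and Fatou's lemma gives
$$t_+\int_{w=w_+}\beta\,d\mu\le\int_{\mathcal R\cap\{w=w_+\}}\beta\,d\mu .$$
By reflection, $\mathbf s_y=t_-\mathbf e_-$ with $t_->0$, and the corresponding inequality holds on $z=z_-$.

Now $\mathbf s_x\wedge\mathbf s_y=-t_+t_-m_0$. By (6.2), $t_+t_-\to1$ as $\mathcal R$ shrinks to $V$. Multiplying the two inequalities and passing to the limit,
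$$\int_{w=w_+}\beta\,d\mu\cdot\int_{z=z_-}\beta\,d\mu\le\big(m_0\beta(V)\big)^2 .$$
The atom at $V$ already contributes $m_0\beta(V)$ to each factor. Since $\beta>0$, neither edge carries any other mass.

**Step 4. Conclusion.** Now (6.3) gives $\mathbf j(\Psi)=g(V)\mathbf e_-+f(V)\mathbf e_+$. So (4.2) reads
$$\int[\Psi_1,\Psi_2]\,d\mu=m_0\,[\Psi_1,\Psi_2](V).$$
By (3.3), we can choose a bracket that is positive at every non-vacuum state. Hence $\mu=m_0\delta_V$. Finally, (1.1) gives $\nu\{V\}=\nu\{V\}^2$, so $\nu=\delta_V$. ∎

## 7. Proof of Theorem 1

We use two standard results of Murat and Tartar [15].

- A sequence that is bounded in $W^{-1,\infty}_{\rm loc}$, and is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and a locally bounded sequence of measures, is precompact in $H^{-1}_{\rm loc}$.
- If two uniformly bounded, weakly convergent sequences of planar vector fields have divergences precompact in $H^{-1}_{\rm loc}$, then their determinant converges weakly to the determinant of their limits.

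### 7.1. The state space

The density components of the two forms in (2.2) are
$$\omega_1=\frac{n\,\mathrm{ch}}\sigma(dk+\varepsilon\sigma u\,dv),\qquad\omega_2=n\,\mathrm{ch}\,(dv+\varepsilon\sigma u\,dk).$$
Thus $dU^i=X_i\omega_1+Y_i\omega_2$, where $(X_i,Y_i)$ are the table entries for the system. Since $\sup_{\mathcal T}\varepsilon\sigma|u|<1$, we have $|dU|^2\approx dn^2+n^2dv^2$. By (2.2), $\nabla_U\mathcal F$ and $\nabla_U\eta^\psi$ are bounded. The same formula shows that $U_w$ and $U_z$ are eigenvectors of $\nabla_U\mathcal F$, and that $U^1_w>0>U^1_z$.

Each intermediate level set of $U^1$ is therefore an arc joining the side $z=z_0$ to the side $w=w_0$. Along it $U^2$ strictly increases, because $dU^1\wedge dU^2$ is a positive multiple of $dk\wedge dv$. So $U$ is injective away from vacuum, and $\Sigma=U(\mathcal T)$ is the region between two graphs over the $U^1$-axis.

On the upper graph $w=w_0$, the slope is $h(\mathrm{sh}-\sigma\,\mathrm{ch})$ for (B) and $(u-\sigma)/(1-\varepsilon\sigma u)$ for (E). Its derivative in $k$ along the graph is, respectively,
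$$-h\,\mathrm{ch}\,(1+\sigma'+\varepsilon\sigma^2-2\varepsilon\sigma u)\qquad\text{and}\qquad-\frac{2\sigma\beta\,(1-\varepsilon u^2)}{(1-\varepsilon\sigma u)^2}.$$
Both are nonpositive by (H1), using $\sqrt\varepsilon|u|\le1$. So the upper graph is concave, and by reflection the lower graph is convex. Hence $\Sigma$ is convex, $\mathcal F$ is Lipschitz on $\Sigma$, and $|\mathcal F|\lesssim|U|\lesssim U^1$.

### 7.2. Hessians

Let $\alpha=\nabla_U\eta$, so that $(X,Y)=\sum_i\alpha_i(X_i,Y_i)$. Put $H_2=G_{vv}-\varepsilon G$, and
$$H_1=Y_v-\varepsilon uY\ \text{ for (B)},\qquad H_1=Y_v-\varepsilon X\ \text{ for (E)}.$$
From (2.1),
$$dX=\sigma Y_v\,dk+(Y+\sigma H_2)\,dv,\qquad dY=(H_2+\varepsilon\sigma Y)\,dk+Y_v\,dv .$$
Subtracting $\sum_i\alpha_i\,d(X_i,Y_i)$ gives
$$\sum_iX_i\,d\alpha_i=\sigma(H_1dk+H_2dv),\qquad\sum_iY_i\,d\alpha_i=H_2dk+H_1dv.$$
The Hessian is the quadratic form $\sum_id\alpha_i\,dU^i$. Therefore
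$$\nabla_U^2\eta=\frac{n\,\mathrm{ch}}2\Big[(H_1+H_2)(1+\varepsilon\sigma u)\,dw^2+(H_1-H_2)(1-\varepsilon\sigma u)\,dz^2\Big]. \tag{7.1}$$

Let $J_*=(\eta_*,q_*)=(J_e-J_b)/\varepsilon$, which has profile $(\mathrm{ch}-1)/\varepsilon$. For $\varepsilon=0$, take the mechanical energy, with profile $v^2/2$. For this pair $H_2=0$, while $H_1=h/\mathrm{ch}$ for (B) and $H_1=1$ for (E). By Lemma 4,
$$\nabla^2\eta_*\approx n(dw^2+dz^2),\qquad-C_\psi\nabla^2\eta_*\le\nabla^2\eta^\psi\le C_\psi\nabla^2\eta_* . \tag{7.2}$$
The constants are uniform along the sequence $\varepsilon_j$ in part 2.

### 7.3. Existence

Let $\Pi$ be the nearest-point projection onto $\Sigma$. Approximate the data in $L^1_{\rm loc}$ by smooth functions with values in $\Sigma\setminus\{0\}$ that equal a constant $U_\infty$ outside a compact set. For $\kappa>0$, solve
$$U_t+\mathcal F(\Pi U)_x=\kappa U_{xx}.$$
The flux is globally Lipschitz. The standard contraction argument gives a global solution with $U-U_\infty\in C_tH^1_x\cap L^2_tH^2_x$ on finite time intervals.

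We check that $\Sigma$ is invariant, by a variant of the argument in [5]. Where $U\notin\Sigma$, almost everywhere $(\Pi U)_x$ either vanishes or is tangent to a side of $\Sigma$. Such tangents are eigenvectors, so $(U-\Pi U)\cdot\mathcal F(\Pi U)_x=0$ a.e. Since $\Pi$ is $1$-Lipschitz,
$$\frac12\frac d{dt}\int|U-\Pi U|^2dx=-\kappa\int(U-\Pi U)_x\cdot U_x\,dx\le0 .$$
Thus $U\in\Sigma$.

The component $U^1\ge0$ solves $U^1_t+(bU^1)_x=\kappa U^1_{xx}$ with a bounded coefficient $b$. By the parabolic Harnack inequality [1], a nonnegative solution of such an equation that vanishes at one point vanishes at all earlier times. Hence $U^1>0$, and the chain rule gives
$$\eta_t+q_x=\kappa\,\eta_{xx}-\kappa\,\nabla^2\eta(U_x,U_x). \tag{7.3}$$
Taking $\eta=\eta_*$ bounds $\kappa\nabla^2\eta_*(U_x,U_x)$ in $L^1_{\rm loc}$. By (7.2), the last term of (7.3) is bounded in $L^1_{\rm loc}$ for every smooth weak entropy.

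We claim that $\kappa U_x\to0$ in $L^2_{\rm loc}$. For fixed $\Delta\in(0,1)$, this follows on $\{|U|\ge\Delta\}$ from the bound just obtained. For the remaining set, put $N(U)=(\Delta^2+|U|^2)^{1/2}$. Multiply the equation by $\kappa\zeta\nabla N(U)$, where $\zeta\ge0$ is a test function, and integrate:
$$\kappa^2\iint\zeta\,\nabla^2N(U_x,U_x)=\kappa\iint\zeta\,\nabla^2N(U_x,\mathcal F)+O(\kappa).$$
We have $0\le\nabla^2N\le1/N$ and $|\mathcal F|\lesssim|U|$. By Cauchy–Schwarz, the left side is bounded uniformly in $\kappa\le1$ and $\Delta$. On $\{|U|\le\Delta\}$ we have $\nabla^2N\ge1/(3\Delta)$, so
$$\kappa^2\iint_{|U|\le\Delta}\zeta\,|U_x|^2\lesssim\Delta .$$
This proves the claim.

It follows that $\kappa\eta_{xx}\to0$ in $H^{-1}_{\rm loc}$, so $\eta_t+q_x$ is precompact in $H^{-1}_{\rm loc}$. Apply the second result of Murat and Tartar to a countable dense set of profiles. At almost every point, the Young measure of $(w,z)$ satisfies (1.1) for these profiles, and by (2.3) for all profiles.

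By Theorem 2, the Young measure of $U$ is a Dirac mass. Hence a subsequence converges a.e. to a weak solution with values in $\Sigma$.

For any convex $C^1$ entropy, second differences show that $\nabla\eta(U)\cdot U_{xx}\le\eta(U)_{xx}$ in distributions. So the viscous solutions satisfy $\eta_t+q_x\le\kappa\eta_{xx}$. If the pair is continuous on $\Sigma$, this inequality passes to the limit together with its initial term. This proves part 1.

### 7.4. Compactness and the Newtonian limit

Let $J_j^\psi$ and $J_{*,j}$ be the entropy pairs with parameter $\varepsilon_j$. By (7.2), the pairs $C_\psi J_{*,j}\pm J_j^\psi$ are convex. Along $U^j$ they are uniformly bounded fields with nonpositive divergence. Hence $\operatorname{div}J_j^\psi(U^j)$ is a locally bounded sequence of measures, and it is precompact in $H^{-1}_{\rm loc}$.

By Lemma 4, $J_j^\psi\to J^\psi$ uniformly on $\mathcal T$. The Young measure of $(w^j,z^j)$ therefore satisfies (1.1) with parameter $\varepsilon$. Theorem 2 gives a subsequence of $U^j$ converging a.e., hence in $L^r_{\rm loc}$ for $r<\infty$. The conservation laws pass to the limit.

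Finally, suppose $\eta^\psi$ is convex for the parameter $\varepsilon$. By (7.1) and Lemma 4, there are numbers $b_j\to0$ such that $\eta_j^\psi+b_j\eta_{*,j}$ is convex. The corresponding entropy inequalities converge to the inequality for $\eta^\psi$. This proves part 2. ∎
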